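\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\len}{length}
\newcommand{\kk}{\Bbbk}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\mathbf d}
\newcommand{\sO}{\mc O}
\newcommand{\sC}{\mc C}
\newcommand{\sF}{\mc F}
\newcommand{\sP}{\mc P}
\newcommand{\sR}{\mc R}
\newcommand{\op}{\mathrm{op}}

\title{Noncommutative surfaces in the Sklyanin quotient ring}
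\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14A22, 16S38, 16W50; Secondary: 14E07, 14H52, 16P40}
\keywords{Sklyanin algebras, noncommutative minimal models, Cremona transformations}

\begin{document}

\begin{abstract}
A basic problem in noncommutative projective geometry is to classify the surfaces birational to the generic noncommutative plane. Rogalski, Sierra and Stafford described the noetherian maximal orders that contain a Sklyanin algebra and have the same graded quotient ring. We remove both the containment and the maximality hypotheses.

\smallskip\noindent
{\bf Theorem A:} {\it Let $S$ be a quadratic three dimensional Sklyanin algebra that is not finite over its centre, and let $R$ be any connected graded noetherian algebra with the same graded quotient ring. Then, up to isomorphism and Veronese rings, $R$ is an equivalent order to a blowup of $S^{(3)}$ in at most eight points or to a Van den Bergh quadric.}

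\smallskip\noindent
We deduce that the minimal models in this quotient ring have the form expected by those authors, and prove their factorisation conjecture for elliptic algebras birational to $S$. We also obtain a Noether--Castelnuovo theorem for the function skewfield of $S$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Artin's programme for noncommutative projective surfaces \cite{Ar} has two parts: to list the function skewfields, and to describe the graded algebras that belong to each of them. The generic entry on his conjectural list comes from the Sklyanin algebra $S$. This paper concerns the second part of the programme for that entry, and answers the following question.

\smallskip
\centerline{\em Which connected graded noetherian algebras have the same graded quotient ring as $S$?}
\smallskip

The commutative model is the theorem of Noether and Castelnuovo. A birational map from $\mathbb P^2$ is given by a linear system. Noether's inequality produces base points of large multiplicity, and a quadratic transformation centred at those points lowers the degree of the system. See \cite{Pa} for maps that preserve a smooth cubic.

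The known noncommutative classifications in this birational class begin with an inclusion of rings. Orders contained in $S$ or in $T=S^{(3)}$ are described in terms of blowups in \cite{Rg,RSS2,Hi}. For overrings, Rogalski, Sierra and Stafford proved the following.

\begin{theorem}\label{ithm:old}
{\rm (\cite[Theorem~A]{RSS4}.)} Let $S'$ be a Sklyanin algebra or a Van den Bergh quadric, not finite over its centre. A connected graded noetherian maximal order that contains $S'$ and has the same graded quotient ring agrees with $S'$ up to Veronese rings.
\end{theorem}

Particular birational maps, including the Cremona transformation, were constructed in \cite{PV,Pr,RSS5}, and Rains \cite{Ra1} has developed the birational geometry of surfaces that are given as iterated blowups. What has been missing, as noted in \cite[Introduction]{RSS3}, is a way to compare two algebras that are only known to share a quotient ring. We supply one here.

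To state the results we need some notation. The base field $\kk$ is algebraically closed, of any characteristic. An algebra is \emph{cg} if it is finitely generated and $\mathbb N$-graded with $\kk$ in degree zero. Throughout, $S=S(E,\mc L,\sigma)$, where $\mc L$ has degree $3$ on the elliptic curve $E$ and $\sigma$ is a translation of infinite order. Let $g\in S_3=T_1$ be the central element, and set
\[ Q=Q_{gr}(S),\qquad D=Q_0,\qquad A=T^\circ:=T[g^{-1}]_0 .\]
Write $\nu$ for the $g$-adic valuation and $|x|=-\nu(x)$ for the order of pole of $x\in D$. A subalgebra $\Lambda\subseteq D$ is filtered by $\Lambda_j=\{x\in\Lambda:|x|\le j\}$. For rational $\lambda>0$ and a central variable $z$, put
\[ \sR(\Lambda,\lambda)=\bigoplus_{n\ge0}\Lambda_{\lambda n}z^n .\]
Changing $\lambda$ is harmless up to Veronese rings, since $\sR(\Lambda,l/m)^{(m)}\cong\sR(\Lambda,1)^{(l)}$. The blowup $T(\dd)\subseteq T$ of \cite{Rg,RSS2}, at an effective divisor $\dd$ on $E$ of degree at most $8$, is $\sR(T(\dd)^\circ,1)$.

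Conics through two points of $E$ define a subalgebra of $D$ that we call a \emph{quadric}; it is the affine ring of one of the quadrics of \cite{VdB}. Conics through three points define automorphisms of $D$, the \emph{quadratic transformations}. See Definition~\ref{def:quad}. Two orders $\Lambda,\Gamma$ in $D$ are \emph{equivalent} if $a\Lambda b\subseteq\Gamma$ and $a'\Gamma b'\subseteq\Lambda$ for some nonzero $a,b,a',b'\in D$. An order is \emph{maximal} if no strictly larger order is equivalent to it.

\begin{theorem}\label{ithm:main}
{\rm (See Section~\ref{ARBITRARY}.)} Let $R$ be a cg noetherian domain with $Q_{gr}(R)=D[z^{\pm1}]$, where $z$ is central of degree one, and put $\Lambda=\sum_nR_nz^{-n}$.
\begin{enumerate}
\item For some rational $\lambda>0$, the ring $\sR(\Lambda,\lambda)$ contains $R$ and is a finite $R$-module on both sides.
\item After applying finitely many quadratic transformations and an inner automorphism of $D$, the order $\Lambda$ is equivalent to an order $\Gamma$ that is either a quadric or $T(\dd)^\circ$ with $0\le\deg\dd\le8$.
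\item If $R$ is a maximal order, then $R=\sR(\Lambda,\lambda)$ and $\Lambda\cong\End_\Gamma(M)$ for a reflexive right ideal $M$ of $\Gamma$.
\end{enumerate}
\end{theorem}

Theorem~A follows on passing to $R^{(3)}$. If $R\supseteq T$, then comparing growth rates gives $\Lambda=A$, which recovers Theorem~\ref{ithm:old} for the plane. In characteristic zero, cubic Sklyanin algebras and Van den Bergh quadrics are birational to quadratic Sklyanin algebras \cite{PV,RSS5}. So Theorem~\ref{ithm:main} also covers, up to Veronese rings, every cg noetherian order in their graded quotient rings.

Let $T_{(g)}=\bigoplus_{j\in\mathbb Z}D_jg^j$, and consider the cg noetherian subalgebras of $T_{(g)}$ with graded quotient ring $Q_{gr}(T)$. Following \cite[Remark~7.9]{RSS4}, call such an algebra a \emph{minimal model} if it is maximal under inclusion. That remark expects minimal models to be endomorphism rings over planes and quadrics.

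\begin{corollary}\label{icor:min}
{\rm (See Section~\ref{ARBITRARY}.)} Each of these algebras lies in a minimal model. Every minimal model is isomorphic to $\sR(\End_\Gamma(P),1)$, where $\Gamma$ is $A$ or a quadric and $P$ is a reflexive right ideal of $\Gamma$.
\end{corollary}

An \emph{elliptic algebra} of degree $\delta\ge2$ is a cg domain with a central element of degree one, modulo which it is the twisted homogeneous coordinate ring of an elliptic curve for a sheaf of degree $\delta$ and an automorphism of infinite order. The next result proves \cite[Conjecture~8.13]{RSS4} in the Sklyanin birational class. Rains \cite{Ra2} approaches elliptic algebras by deformation theory, and determines them in many cases.

\begin{theorem}\label{ithm:ell}
{\rm (See Theorem~\ref{thm:ell} and Section~\ref{ARBITRARY}.)} Let $T'$ be an elliptic algebra of degree $\delta$ with $Q_{gr}(T')_0\cong D$. If $\delta\ne8$, then $T'\cong T(\dd)$ for some $\dd$. If $\delta=8$, the same holds for every one-point blowup of $T'$. Thus any two such algebras are linked by finitely many blowups and blowdowns.
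\end{theorem}

\begin{corollary}\label{icor:aut}
{\rm (See Section~\ref{ARBITRARY}.)} The group $\operatorname{Aut}_\kk D$ is generated by the quadratic transformations, the graded automorphisms of $T$, and the conjugations by nonzero homogeneous elements of $Q$.
\end{corollary}

Here is an outline of the proof. Each nonscalar $x\in\Lambda$ defines a pencil $x=t$, whose generic member is a curve on the Sklyanin plane over $\kk(t)$. This curve has a degree, and multiplicities at points of $E$. The difficulty is that two such curves might meet in ``base points'' that are invisible on $E$. Section~\ref{INEQUALITY} excludes this, by using Serre duality to bound their intersection number in terms of the growth of $\Lambda$. The quantity we bound is modelled on Katz's index of rigidity \cite{Ka}. Noether's reduction, which is used for divisor classes on noncommutative blowups in \cite{Ra1}, then applies. When it stops, Section~\ref{FIBRES} produces a finitely generated module over a plane or a quadric on which $\Lambda$ acts.

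Finally, we note what is not proved. Up to Veronese rings, our results cover $Q_{gr}(R)=D[z^{\pm1};\phi]$ whenever a power of $\phi$ is inner. We do not treat automorphisms $\phi$ of infinite outer order, nor \cite[Conjecture~8.13]{RSS4} for other skewfields.

\section{Generalities}\label{GENERAL}

This section collects the results that we quote, and reduces the problem to orders with a well-behaved associated graded ring. Modules are right modules unless stated otherwise, and ``torsion'' means Goldie torsion. A subscript $F$ denotes extension of scalars to a field $F$.

By \cite{ATV1,ATV2}, $S$ is a noetherian regular domain, $S/gS=B(E,\mc L,\sigma)$, and $A$ is simple with centre $\kk$. Hence each $A_F$ is simple. With $\tau=\sigma^3$ we have $\gr D=\kk(E)[w^{\pm1};\tau]$, and we write $\bar x\in\gr D$ for the symbol of $x\in D$. An \emph{orbit} is a $\tau$-orbit of closed points. Multiplication of sections of two invertible sheaves on $E$ of degrees at least $2$ is surjective, unless the sheaves are isomorphic of degree $2$ \cite[Lemma~3.1]{Rg}.

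A \emph{sheaf} is an object $\sF$ of $\qgr S_F$, and $\sF^\circ=\sF[g^{-1}]_0$. This category has homological dimension two and Serre duality with twist $(-3)$, and $\sO(j)$ has the same cohomology as on $\mathbb P^2$; see \cite{DV}. Since $S[g^{-1}]$ is strongly graded,
\[ \varinjlim_j\Ext^i(\sF,\mc G(3j))=\Ext^i_{A_F}(\sF^\circ,\mc G^\circ).\]
The sheaves killed by $g$ form $\coh E_F$, and $\sO_p(1)=\sO_{\sigma p}$. If $\sF$ is $g$-torsionfree, we regard $\sF(-3)$ as a subsheaf of $\sF$ with quotient $\sF|_E$. Then $\Ext^i(\sF,\mc G)=\Ext^i_E(\sF|_E,\mc G)$ for $\mc G\in\coh E_F$ \cite[Lemma~4.7]{RSS3}.

We will use the fact that $C\otimes S$ is right noetherian for every right noetherian algebra $C$; compare \cite[\S4]{ASZ}. It suffices to check this modulo $g$. There a graded right ideal $I$ generates a subsheaf $\mc I$ of the noetherian sheaf $C\otimes\sO_E$, and finitely many elements of $I$ generate $\mc I$. Their sheaf of relations has no $H^1$ after a large twist, so they generate $I$ in large degree. The same fact follows for $T$, $A$ and $D$, and on the left.

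\begin{definition}
An order $\Lambda$ in $D$ is \emph{discrete} if $\gr\Lambda$ is cg. It is \emph{full} if moreover $\gr\Lambda$ equals some $B(E,\mc N,\tau)=\bigoplus H^0(\mc N_j)w^j$ in large degree. It is \emph{elliptic} if equality holds in all degrees and $\deg\mc N\ge2$.
\end{definition}

\begin{theorem}\label{thm:quoted}
{\rm (\cite{AS}, \cite{RSS1}, and \cite[\S3, Theorem~1.8, Remarks~1.3, Corollary~1.9]{RSS2}.)}
\begin{enumerate}
\item Every subalgebra of $B(E,\mc N,\tau)$ is finitely generated and noetherian.
\item If $\Lambda$ is discrete, then $\gr\Lambda$ is noetherian, and $\gr_j\Lambda=H^0(\mc A\mc N_j)w^j$ for $j\gg0$, where $\mc N$ is ample and $\mc A$ is an ideal sheaf. On either side, $\qgr(\gr\Lambda)\simeq\coh E$. The shift moves points by $\tau^{\pm1}$ and raises the degree of an invertible sheaf by $\deg\Lambda:=\deg\mc N$.
\item An order contained in an elliptic order $\Gamma$ is equivalent to the affine ring of the blowup of $\sR(\Gamma,1)$ at an effective divisor of degree less than $\deg\Gamma$.
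\item An order contained in $A$ has the descending chain condition on ideals.
\end{enumerate}
\end{theorem}

As $\dim\Lambda_j\sim(\deg\Lambda)j^2/2$, equivalent discrete orders have the same degree. Since $\tau$ has no finite orbit, Part~(2) shows that every finitely generated graded torsion $\gr\Lambda$-module $L$ satisfies
\begin{equation}\label{eq:finite}
\sum_{m\in\mathbb Z}\dim\Hom_{\qgr}(L,L(m))<\infty .
\end{equation}

\begin{proposition}\label{prop:full}
Every discrete order $\Lambda$ lies in a full discrete order of the same degree.
\end{proposition}

\begin{proof}
Let $U=\bigoplus\Lambda_jg^j\subset T_{(g)}$, so that $U/gU=\gr\Lambda$. By Theorem~\ref{thm:quoted}(2), the ring
\[ B'=\{f\in\gr D: f\gr_j\Lambda\subseteq\gr\Lambda\text{ for }j\gg0\}\]
equals $B(E,\mc A\mc N(\mc A^\tau)^{-1},\tau)$, and is a finitely generated left $\gr\Lambda$-module. Consider the bimodules given by right local cohomology,
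\[ L_j=H^1_{\mathfrak m}(U/g^jU)=\{y\in T_{(g)}:yU_a\subseteq U+g^jT_{(g)}\text{ for }a\gg0\}\big/(U+g^jT_{(g)}).\]
Thus $L_1=B'/\gr\Lambda$. Invertible sheaves of positive degree on $E$ have no $H^1$, so each $H^2_{\mathfrak m}(U/g^iU)$ vanishes in large degree. Hence $0\to L_i(-j)\to L_{i+j}\to L_j\to0$ is exact in large degree.

Let $J^j$ be the ideal of elements of $U$ that kill $L_j$ on the right in large degree, with $J^0=U$. An element of $J^j_m$ acts on $L_{j+1}$ through a morphism $L_1\to L_1(m-j)$ of left modules in $\qgr$. By \eqref{eq:finite}, the ideal $J=\bigcap J^j$ therefore has bounded codimension in each degree. So $I=J^\circ$ has finite codimension in $\Lambda$, as do its powers. The set
\[ \Lambda'=\bigcup_l\{y\in D:yI^l\subseteq\Lambda\}\]
is a ring containing $\Lambda$, with $\gr\Lambda'\subseteq B'$. We show that equality holds in large degree.

Choose homogeneous right generators $r_1,\dots,r_s$ of $J$ with $r_1\notin gU$. Let $N=Ur_1^{-1}$, and define $\psi:N\to Y=(T_{(g)}/U)^s$ by $y\mapsto(yr_i)$. Its image lies in $(Ub^{-1}/U)^s$ for some homogeneous $b\in U\smallsetminus gU$. This is a noetherian submodule of $Y$ with $g$-torsionfree quotient. By the Artin--Rees lemma, $\psi(N)\cap g^jY\subseteq g\psi(N)$ for some $j\ge1$.

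For $m\gg0$, any $f\in B'_m$ lifts to an element $y$ representing a class in $L_j$, and then $yr_i\in U+g^jT_{(g)}$ for all $i$. Changing $y$ modulo $g^j$, we may assume that $y\in N$. So $\psi(y)=g\psi(y')$ with $y'\in N$. Now $(y-gy')g^{-m}$ lies in $\Lambda'$ and has symbol $f$.
\end{proof}

Let $\Gamma$ be elliptic, and let $N$ be a finitely generated torsion $\Gamma_F$-module. For a good filtration, $\gr N$ defines a sheaf of finite length on $E_F$. We write $\mu_o(N)$ for its total length on the orbit $o$. This number is unchanged by shifts. So, as for characteristic cycles, it is independent of the filtration and additive in $N$.

\section{Curves and quadratic transformations}\label{CURVES}

In this section we describe the effect of imposing base points on a sheaf, and construct the quadrics and the quadratic transformations.

A \emph{curve} is a $g$-torsionfree sheaf $\sC$ such that $\sC^\circ$ is a simple $A_F$-module. Its \emph{degree} $d\ge1$ is given by $\chi(\sC(j))=dj+\chi(\sC)$, and $\sC|_E$ has length $3d$. Twists and nonzero subsheaves of $\sC$ are curves of the same degree.

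\begin{lemma}\label{lem:bound}
If $\sC,\sC'$ are curves of degrees $d,d'$, then $\chi(\sC,\sC')=-dd'$ and
\[ \chi(\sC)\le h^0(\sC)\le\max(\chi(\sC),0)+d^3 .\]
\end{lemma}

\begin{proof}
The spaces $H^0(\sC(-3j))\subset\sC^\circ$ decrease to a finite dimensional submodule, which must be zero. So $\bigoplus_jH^0(\sC(j))$ is finitely generated and saturated. It therefore has a minimal resolution
\[ 0\to\bigoplus_{i=1}^rS_F(-b_i)\to\bigoplus_{i=1}^rS_F(-a_i),\]
with both sequences nondecreasing. Here $b_i>a_i$ and $\sum(b_i-a_i)=d$, which gives the formula for $\chi(\sC,\sC')$. Also $H^2(\sC)=0$ by duality.

If $b_i\le a_{i+1}$ for some $i<r$, then the matrix of the resolution is block triangular with square diagonal blocks. This contradicts the simplicity of $\sC^\circ$. Hence $b_r\le a_1+d$. If $h^0(\sC)\ne0$, then $a_1\le0$, and so $h^1(\sC)\le\sum h^2(\sO(-b_i))\le d^3$.
\end{proof}

Let $\dd$ be an effective divisor of degree $e$ on $E$. For a $g$-torsionfree sheaf $\sF$, set $\sF|_\dd=\sF|_E\otimes\sO_\dd$ and $\Theta_\dd\sF=\ker(\sF\to\sF|_\dd)$. The functor $\Theta_\dd$ preserves surjections. The inclusion $\sF(-3)\subseteq\Theta_\dd\sF$ gives an exact sequence
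\begin{equation}\label{eq:theta}
0\to\sF|_\dd(-3)\to(\Theta_\dd\sF)|_E\to\ker(\sF|_E\to\sF|_\dd)\to0,
\end{equation}
whose first term is a sheaf on $\tau^{-1}\dd$. In particular, we can move the part of $\sC|_E$ at a point $p$ to $\tau^{-1}p$ without changing $\sC^\circ$. Repeating this and twisting by a multiple of $3$, we can arrange that $\sC|_E$ meets each orbit of $\kk$-points in at most one prescribed point.

Fix $b\in\{1,2,3\}$ and define
\[ \dd_j=\sigma^{(b-3)j}\dd,\qquad \Phi_j\sF=(\Theta_{\dd_j}\sF)(b),\qquad \sF^{(j)}=\Phi_{j-1}\cdots\Phi_0\sF .\]
Equivalently, $\sF^{(j)}=\sF_j(bj)$, where $\sF_j=\Theta_{\tau^{1-j}\dd}\cdots\Theta_{\tau^{-1}\dd}\Theta_\dd\sF$. Let $W_j\subseteq S_b$ consist of the elements whose images modulo $g$ vanish on $\dd_j$, and put $W_{i,j}=W_iW_{i+1}\cdots W_{i+j-1}$. Then
\begin{equation}\label{eq:W}
H^0(\sF^{(i)})\,W_{i,j}\subseteq H^0(\sF^{(i+j)}).
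\end{equation}

\begin{lemma}\label{lem:iterate}
\begin{enumerate}
\item If $\sC$ is a curve of degree $d$ and $\ell=\len\sC|_\dd$, then
\[ h^0(\sC^{(j)})\le\max(bd-\ell,0)\,j+O(1).\]
\item Let $\sP$ be $g$-torsionfree with $\sP|_E$ invertible. Then $\sP_j$ has colength $e\binom{j+1}2$ in $\sP$. For $j\ge1$ we have $\sP_j\cap\sP(-3)=\sP_{j-1}(-3)$, and the image of $\sP_j$ in $\sP|_E$ has colength $ej$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\ell_j=\len\sC^{(j)}|_{\dd_j}$, so that $\chi(\sC^{(j+1)})=\chi(\sC^{(j)})+bd-\ell_j$. A local equation for $\dd_{j+1}$ has kernel and cokernel of equal length on $\sC^{(j+1)}|_E$. Thus \eqref{eq:theta} gives $\ell_{j+1}\ge\ell_j$. Now apply Lemma~\ref{lem:bound}.

(2) By \eqref{eq:theta} and induction, $\sP_j|_E$ is the sum of $\sO_{\tau^{-j}\dd}^{\oplus j}$ and an invertible sheaf $\mc A_j$, and $\sP_{j+1}/\sP_j(-3)=\mc A_j(-\tau^{-j}\dd)=\mc A_{j+1}$. The $\mc A_j$ embed in $\mc A_0=\sP|_E$, and the assertions follow.
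\end{proof}

The next construction is that of Presotto and Van den Bergh \cite{PV,Pr}. We include a proof because we need divisors that are not reduced, or that have several points on one orbit.

\begin{proposition}\label{prop:cremona}
Let $b=2$ and $e\in\{2,3\}$. If $e=3$, assume that $\sO_E(\dd_j)\not\cong\mc L$ for all $j\ge0$.
\begin{enumerate}
\item For $i\ge0$, the space $W_{i,e}\cap gS$ is spanned by an element $h_i$ with $\nu(h_i)=1$, and $h_iW_{i+e,j}=W_{i,j}h_{i+j}$.
\item Put $H_j=h_0h_e\cdots h_{e(j-1)}$. There is an elliptic order $A^\dd$ of degree $e(6-e)$ with $A^\dd_j=W_{0,ej}H_j^{-1}$.
\item If $e=3$, some automorphism of $D$ preserves $\nu$ and maps $A^\dd$ onto $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\mc I_{i,j}=\Phi_{i+j-1}\cdots\Phi_i\sO\subseteq\sO(2j)$. We claim that $H^0(\mc I_{i,j})=W_{i,j}$, and that $H^1(\mc I_{i,j}(l))=0$ for $l\ge-1$. This is clear for $j=0$, and for $j=1$ it follows from the hypothesis on $\dd$. Castelnuovo--Mumford regularity \cite{Jo} then gives a linear resolution
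\[ 0\to\sO(-2)^{r'}\to\sO(-1)^r\to W_i\otimes\sO\to\mc I_{i,1}\to0 .\]
Apply $\Phi_{i+j}\cdots\Phi_{i+1}$, noting that $\Phi_{l+1}(\sF(-1))=(\Phi_l\sF)(-1)$. We obtain an exact sequence
\[ 0\to\mc K\to W_i\otimes\mc I_{i+1,j}\to\mc I_{i,j+1}\to0\]
and a map $\mc I_{i,j}(-1)^r\to\mc K$ whose cokernel has finite length. Let $\mc K'$ be its kernel. Up to sheaves of finite length, $\mc K$ and $\mc K'$ are the original syzygies twisted by $2j$. So $H^2(\mc K')=0$, and $H^2(\mc K(l))=0$ for $l\ge-1$. The claim for $j$ now gives $H^1(\mc K)=0$, and hence the claim for $j+1$.

By Lemma~\ref{lem:iterate}(2), $\dim W_{i,j}$ is $(j+1)^2$ if $e=2$ and $\binom{j+2}2$ if $e=3$. For $j\ge1$, its image modulo $g$ is a complete linear system of dimension $(6-e)j$. Hence $\dim(W_{i,j+e}\cap gS)=\dim W_{i,j}$. This produces $h_i$ and shows that
\begin{equation}\label{eq:normal}
h_iW_{i+e,j}=W_{i,j+e}\cap gS=W_{i,j}h_{i+j}.
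\end{equation}
Lemma~\ref{lem:iterate}(2) also shows that $g^2\notin W_{i,3}$, so $\nu(h_i)=1$.

(2) By \eqref{eq:normal}, the space $W_{0,ej}H_j^{-1}$ is the $j$th power of $W_{0,e}h_0^{-1}$, and it meets $D_{j-1}$ in the $(j-1)$th power. So the union is an algebra with the stated filtration. Its associated graded ring is generated by a complete linear system of degree $e(6-e)$.

It remains to identify the quotient ring. Fix $l$. For $j\gg0$, the sheaf $(\sO(-l))^{(ej)}$ has no $H^2$ and has positive Euler characteristic, so it has a section $u\ne0$. By functoriality $S_lu\subseteq H^0(\mc I_{0,ej})=W_{0,ej}$. Hence the quotient ring of $A^\dd$ contains $s's^{-1}$ for all nonzero $s,s'\in S_l$, and so it is $D$.

(3) The sheaves $\mc G_i=(\mc L_2(-\dd_i))^{\sigma^{2i}}$ have degree $3$, and summing divisors in the group law gives $\mc G_i\cong\mc G_0^{\sigma^i}$. Since $W_{i,2}\cap gS=0$, the products $W_iW_{i+1}$ satisfy the defining relations of $S'=S(E,\mc G_0,\sigma)$. We obtain surjections $\iota_i:S'_j\to W_{i,j}$ with $\iota_i(ss')=\iota_i(s)\iota_{i+j}(s')$ for $s\in S'_j$. They are bijective by dimension, and we may take $h_i=\iota_i(g')$, where $g'$ is the central element of $S'$. Then $s(g')^{-j}\mapsto\iota_0(s)H_j^{-1}$ is a filtered isomorphism $(S')^\circ\to A^\dd$. Finally $S'\cong S$, because $\mc G_0$ is a translate of $\mc L$.
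\end{proof}

\begin{definition}\label{def:quad}
A \emph{quadratic transformation} is an automorphism as in Proposition~\ref{prop:cremona}(3). A \emph{quadric} is an order $A^{p+q}$ with $p\ne q$.
\end{definition}

\begin{remark}
These quadrics are Van den Bergh's. Order the points so that $p\ne\tau q$. Let $U_{2i},U_{2i+1}\subset S_1$ be the pencils vanishing at $\sigma^{-i}p$ and $\sigma^{1-i}q$ respectively. Then $W_i=U_{2i}U_{2i+1}$, and $g\notin U_iU_{i+1}U_{i+2}$ by Lemma~\ref{lem:iterate}(2). So the $U_i$ satisfy the cubic relations of the corresponding helix of degree two sheaves on $E$. These relations define a cubic regular $\mathbb Z$-algebra \cite[Proposition~5.1.2]{VdB}. By dimension, the $W_{i,j}$ form its second Veronese.
\end{remark}

\section{Generic fibres}\label{FIBRES}

In this section we attach a curve to an element $x\in D$ with $n=|x|\ge1$. We then show that if this curve has the least possible degree, for a suitable $x\in\Lambda$, then $\Lambda$ stabilises a finitely generated module.

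Let $F=\kk(t)$ act on $Q$ with $t$ acting as left multiplication by $x$. Then $D$ is a torsion $\Gamma_F$-module for every elliptic order $\Gamma$. Any two nonzero submodules intersect, and finitely generated torsion $A_F$-modules have finite length. So $D$ has a unique simple $A_F$-submodule $C_x$, the \emph{generic fibre} of $x$. A \emph{curve of $x$} is a curve $\sC$, given by a graded submodule of $Q$, with $\sC^\circ=C_x$. Its degree is written $d(x)$. Thus $C_x$ has growth $3d(x)j+O(1)$.

\begin{lemma}\label{lem:nef}
Let $\sC$ be a twist of a curve of $x$, and suppose that $3b-e\ge2$, where $e=\deg\dd$. Then
\[ b\,d(x)-\len\sC|_\dd\ge n(3b-e).\]
\end{lemma}

\begin{proof}
Twisting $\sC$ and translating $\dd$ together, we may assume that $\sC(-3n)$ has a nonzero section $c\in Q$. By \eqref{eq:W}, $cS_{3n}W_{0,j}\subseteq H^0(\sC^{(j)})$. For each $0\le i<n$, choose $(3b-e)j$ elements of $g^iS_{3n-3i}W_{0,j}$ that are independent modulo $g^{i+1}$. Let $V$ be the span of all these elements. Its nonzero members have valuations in $[0,n-1]$, while $\nu(x)=-n$. So the sum $\sum_lx^lcV$ is direct, and $h^0(\sC^{(j)})\ge n(3b-e)j$. Compare this with Lemma~\ref{lem:iterate}(1).
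\end{proof}

\begin{lemma}\label{lem:transform}
Let $\dd$ be as in Proposition~\ref{prop:cremona}, let $\sC$ be a curve of $x$, and put $\ell=\len\sC|_\dd$. Then some nonzero $c\in D$ satisfies
\[ \dim_{\kk(x)}\kk(x)cA^\dd_j\le e(2d(x)-\ell)j+O(1).\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:nef}, applied to each $\sC^{(j)}$, shows that $\chi(\sC^{(j)})$ strictly increases. So some $\sC^{(el)}$ has a nonzero section $c_0\in Q_{2el}$. Put $c=c_0H_l^{-1}$. By Proposition~\ref{prop:cremona}(1), the spaces $cA^\dd_j$ and $c_0W_{el,ej}$ differ by right multiplication by a homogeneous element. Apply \eqref{eq:W} and Lemma~\ref{lem:iterate}(1).
\end{proof}

For the rest of the section, fix a full discrete order $\Lambda$ of degree $\delta$, and $n\ge3$ such that $\gr_j\Lambda=H^0(\mc N_j)w^j$ for $j\ge n$. For $r\in\Lambda$ with $|r|\ge n$, let $Z(r)$ be the zero divisor of $\bar r$ as a section of $\mc N_{|r|}$. Let $x\in\Lambda$ have $|x|=n$.

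Fix also an elliptic order $\Gamma$, and a finite dimensional generating space $V\ni1$ for $\Lambda$. Let $\Sigma=\Sigma(\Lambda,\Gamma)$ be the finite set of orbits $o$ that have $\mu_o(V\Gamma/\Gamma)\ne0$ or that meet one of the divisors defining $\gr\Lambda$ and $\gr\Gamma$ inside $\gr D$. The module $V^{a+1}\Gamma/V^a\Gamma$ is a quotient of a sum of copies of $V\Gamma/\Gamma$. So for $o\notin\Sigma$, the function $\mu_o$ vanishes on all finitely generated submodules of $\Lambda\Gamma/\Gamma$.

\begin{lemma}\label{lem:mult}
Let $N\ne0$ be a finitely generated $\Gamma_F$-submodule of $\kk(x)\Lambda\Gamma$. For every orbit $o\notin\Sigma$ on $E_F$, the number $\mu_o(N)$ is the degree of the part of $Z(x)$ on $o$.
\end{lemma}

\begin{proof}
Write $N=\kk(x)M^0$, with $M^0\subseteq\Lambda\Gamma$ finitely generated over $\Gamma$, and put $M^a=\sum_{i\le a}x^iM^0$. The surjections $x:M^a/M^{a-1}\to M^{a+1}/M^a$ are bijective for $a\gg0$. So the cokernels of the injections $x-t:M^a_F\to M^{a+1}_F$ stabilise, and their limit is $N$. The numbers $\mu_o(M^a/M^0)$ are bounded, so $\mu_o(M^{a+1}/M^a)=0$ for $a\gg0$.

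Choose $0\ne u\in M^0\cap\Gamma$ with $xu\in\Gamma$. Additivity gives
\[ \mu_o(N)=\mu_o\bigl(\Gamma_F/(xu-tu)\Gamma_F\bigr)-\mu_o(\Gamma/u\Gamma).\]
The symbol of $xu-tu$ is $\bar x\bar u$, and the result follows.
\end{proof}

\begin{proposition}\label{prop:stable}
Suppose that $Z(x)$ meets no orbit of $\Sigma$, and that some nonzero $c\in D$ satisfies
\[ \dim_{\kk(x)}\kk(x)c\Gamma_j\le(\deg\Gamma)nj+O(1).\]
Then $\Lambda P=P$ for some nonzero finitely generated $\Gamma$-submodule $P$ of $D$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\kk[x]c\Gamma$ is finitely generated over $\Gamma$.} Consider the modules $N^a=\bigoplus_j(\sum_{i\le a}x^ic\Gamma_j)g^j$ over the Rees ring of $\Gamma$. As in the last proof, $Y=N^{a+1}/N^a$ is independent of $a\ge a_0$. Therefore $\dim Y_j=\dim_{\kk(x)}\kk(x)c\Gamma_j$.

The module $N^{a+1}T_{(g)}/N^aT_{(g)}$ has length $n$. So the $g$-torsion submodule of $Y$ is filtered by $\gr\Gamma$-modules of total rank $n$, and has dimension at least $(\deg\Gamma)nj-O(1)$ in degree $j$. The hypothesis now forces $Y^\circ$ to be finite dimensional. Thus $\kk[x]c\Gamma/(N^{a_0})^\circ$ is a union of finite dimensional modules. These have zero $\Ext^1_\Gamma(-,\Gamma)$, since $\Gamma$ is Cohen--Macaulay of dimension two \cite[\S4]{RSS4}. So an embedding $(N^{a_0})^\circ\to\Gamma$ extends to an embedding of $\kk[x]c\Gamma$.

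\emph{Step 2: $\Lambda\Gamma$ is finitely generated over $\kk[x]\otimes\Gamma$.} Take $\gamma\in\Gamma$ with $|\gamma|=1$. Choose $r'\in\Lambda$ with $|r'|\ge n$ and $r=r'\gamma\in\Lambda$. For $a\gg0$, the divisors $Z(x)$ and $\tau^{|r|-a}Z(r)$ are disjoint, so
\[ \gr_a\Lambda=\bar x\gr_{a-n}\Lambda+(\gr_{a-|r|}\Lambda)\bar r .\]
Hence $\Lambda_a\subseteq x\Lambda_{a-n}+\Lambda_{a-1}\Gamma$, which proves the assertion.

Put $P'=\kk[x]c\Gamma\cap\Lambda\Gamma$ and $L=\kk(x)\Lambda\Gamma/\kk(x)P'$. Let $\psi:\Lambda\Gamma\to L$ be the natural map.

\emph{Step 3: $F\psi(\Lambda)$ is finite dimensional over $F$.} By Step~2, the $\Gamma_F$-module $L$ has a good filtration $(L_i)$. By Lemma~\ref{lem:mult}, the support $\mathbf s$ of $\gr L$ lies in the orbits of $\Sigma$. For $i\gg0$, a homogeneous element of $\gr\Gamma$ with no zero on $\tau^i\mathbf s$ acts injectively on $\gr_iL$. Fix $0\ne u\in\Gamma$ with $\Lambda_{2n}u\subseteq\Gamma$. For $y\in\Lambda$ with $|y|=2n$, the zero divisor of $\overline{yu}\in\gr\Gamma$ is $Z(y)+\mathbf u$, where $\mathbf u$ does not depend on $y$.

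Suppose that the assertion fails. Then there are pairs $(a,i)$, with both entries arbitrarily large, and elements $r\in\Lambda_a$, such that $\psi(\Lambda_{a-1})\subseteq L_{i-1}$ and $\psi(r)\in L_i\smallsetminus L_{i-1}$. The set $\tau^i\mathbf s$ misses both $\mathbf u$ and $\tau^aZ(x)$. Since $\mc N_{2n}(-\tau^aZ(x))$ is globally generated, we can choose $y$ so that $Z(y)$ contains $\tau^aZ(x)$ and misses $\tau^i\mathbf s$. Then $\psi(r)(yu)$ has filtration degree exactly $i+2n+|u|$.

On the other hand, $\bar r\bar y$ vanishes on $Z(x)$, so $ry\in x\Lambda_{a+n}+\Lambda_{a+2n-1}$. Also $\Lambda_{a+2n-1}=\Lambda_{a-1}\Lambda_{2n}$ for $a\gg0$. Therefore
\[ \psi(r)(yu)=\psi(ry)u\in F\psi(\Lambda_{a-1})\Gamma_{2n+|u|}\subseteq L_{i-1+2n+|u|},\]
a contradiction.

\emph{Step 4.} As $L$ is $\Gamma$-torsion, some nonzero $v\in\Gamma$ kills $F\psi(\Lambda)$. Thus $P=\Lambda v\Gamma$ lies in $\kk(x)P'$. By Step~2, $P$ is finitely generated over $\kk[x]\otimes\Gamma$, so $f(x)P\subseteq P'$ for some polynomial $f\ne0$. By Step~1, $P$ is finitely generated over $\Gamma$.
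\end{proof}

\section{The intersection inequality}\label{INEQUALITY}

This section contains the key estimate, Proposition~\ref{prop:ineq}. Throughout, $\Lambda$ is a discrete order of degree $\delta$. No homological hypothesis on $\Lambda$ is needed, because the following lemma takes the place of duality for $\Lambda$.

\begin{lemma}\label{lem:inner}
If a $(\Lambda,D)$-bimodule $N$ is torsion over $\Lambda$, then every derivation $\partial:\Lambda\to N$ is inner. Equivalently, $\Ext^1_{\Lambda\otimes D^\op}(D,N)=0$.
\end{lemma}

\begin{proof}
We first reduce to $N=L\otimes_\kk D$, with $L$ a finitely generated torsion left $\Lambda$-module. We may assume that $N$ is finitely generated, hence noetherian, and the conclusion passes to extensions. So it suffices to find a nonzero sub-bimodule $L\otimes D$ in any $N\ne0$.

Choose a finitely generated $\Lambda$-submodule $L\subseteq N$ that is critical. Thus $L$ is either finite dimensional and simple, or infinite dimensional with every nonzero submodule of finite codimension. We claim that any homomorphism $\theta$ from a submodule of $L$ to $L$ is scalar. In the first case this is Schur's lemma. In the second, these maps, identified when they agree on a nonzero submodule, form a division algebra. Give $L$ a good filtration, and give $\theta\ne0$ the least degree $m$ such that $\theta$ sends its domain in $L_i$ into $L_{i+m}$ for all $i\gg0$. This exists because $\theta$ is injective. The symbol of $\theta$ is a nonzero morphism $\gr L\to\gr L(m)$ in $\qgr$. By \eqref{eq:finite} the division algebra is finite dimensional, so it is $\kk$.

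If $L\otimes D\to N$ had a kernel, a shortest nonzero tensor $\sum v_i\otimes d_i$ in it would give a homomorphism $\Lambda v_1\to L$ with $v_1\mapsto v_2$. The claim then contradicts the independence of the $v_i$. This completes the reduction.

So let $N=L\otimes D$, and fix a good filtration $(L_i)_{i\ge0}$. Choose $i_0$ so that $\gr L$ has no finite dimensional submodule in degrees above $i_0$, and
\begin{equation}\label{eq:i0}
\partial(\Lambda_a)\subseteq L_{a+i_0}\otimes D\quad\text{for all }a.
\end{equation}
Filter $N$ by total degree. If $\partial\ne0$, it has a degree $c$ and a symbol $\gr\Lambda\to\gr L\otimes\gr D$, which is a derivation. Let $\partial_i$ be the component of the symbol in $\gr_iL\otimes\gr D$. We construct $v_i\in\gr_iL\otimes\gr_{c-i}D$, with $v_i=0$ for $i<0$, such that
\begin{equation}\label{eq:recursion}
\partial_i(r)=rv_{i-a}-v_ir\qquad(r\in\gr_a\Lambda,\ a\ge1).
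\end{equation}
Given the $v_j$ with $j<i$, the derivation rule shows that $r\mapsto rv_{i-a}-\partial_i(r)$ is right $\gr\Lambda$-linear on $\gr_{\ge1}\Lambda$. Since $\gr D$ is the graded quotient ring of $\gr\Lambda$, this map has the form $r\mapsto v_ir$, as required.

For $i>i_0$, equations \eqref{eq:i0} and \eqref{eq:recursion} give $rv_i=v_{i+a}r$. For each $a\gg0$, some nonzero $r\in\gr_a\Lambda$ kills $\gr_iL$, so $v_{i+a}=0$. Then $(\gr_a\Lambda)v_i=0$ for all $a\gg0$, and so $v_i=0$. Thus $\sum v_i$ lifts to some $v\in L_{i_0}\otimes D$. Subtracting the derivation $r\mapsto rv-vr$ from $\partial$ lowers its degree and preserves \eqref{eq:i0}.

Repeating, we find that $\partial$ is a $\nu$-adic limit of inner derivations given by elements of $L_{i_0}\otimes D$. Evaluate on generators $y_1,\dots,y_m\in\Lambda_a$ of $\Lambda$. These inner derivations then form a subspace of the finite dimensional space $(L_{a+i_0}\otimes D)^m$, for the left action of $D$ on the second factor. Such a subspace is closed, so it contains $\partial$.
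\end{proof}

Let $F$ be $\kk$ or a subfield $\kk(y)$ of $D$. Let $\sC$ be a $g$-torsionfree sheaf over $F$ such that $C=\sC^\circ$ is a nonzero $(F,A)$-sub-bimodule of $D$. For any graded $S$-module $M$, put
\[ \mathsf E^i(M)=\Ext^i(\sC,M\otimes_\kk F),\]
computed in $\operatorname{Qgr}S_F$. These functors commute with direct limits. A \emph{graded bimodule} will mean a finitely generated graded $\Lambda\otimes S^\op$-module, with $\Lambda$ in degree zero. For these, $\mathsf E^i(M)$ is a left $\Lambda_F$-module.

\begin{proposition}\label{prop:duality}
Let $0\ne M\subset Q$ be a graded bimodule. Let $\phi:\mathsf E^1(M)\to L$ be a map of $\Lambda_F$-modules, with $L$ torsion over $\Lambda$. Then $\phi$ vanishes on the image of $\mathsf E^1(M')$ for some nonzero graded sub-bimodule $M'\subseteq M$.
\end{proposition}

\begin{proof}
For the moment, let $L$ be any left $\Lambda_F$-module. For every graded bimodule $N$ there is a natural isomorphism
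\begin{equation}\label{eq:dual0}
\varinjlim_j\Hom_{\Lambda_F}\bigl(\mathsf E^2(N(-3j)),L\bigr)\cong\Hom_{\Lambda\otimes A^\op}(N^\circ,L\otimes_FC).
\end{equation}
Indeed, for $N=\Lambda\otimes S(a)$, Serre duality identifies the $j$th term with $L\otimes_FH^0(\sC(3j-a-3))$. The general case follows from a free presentation, since $\mathsf E^2$ is right exact. The same argument shows that the transition maps are injective.

For $N=M$, the right side of \eqref{eq:dual0} embeds in $\{v\in L\otimes_FD:rv=vr\text{ for all }r\in\Lambda\}$. Write such an element as $\sum v_i\otimes d_i$, with the $d_i$ independent over $F$. Then $\sum Fv_i$ is stable under $\Lambda$. As $\Lambda$ satisfies no polynomial identity, some $r\ne0$ kills this space. So $vr=0$ and $v=0$. Since $L$ was arbitrary, $\mathsf E^2(M(-3j))=0$ for all $j$.

Choose an exact sequence $0\to K\to N\to M\to0$ of graded bimodules, with $N$ free. For $j\gg0$, duality and Serre vanishing give $\mathsf E^1(N(-3j))=0$. So
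\[ 0\to\mathsf E^1(M(-3j))\to\mathsf E^2(K(-3j))\to\mathsf E^2(N(-3j))\to0\]
is exact. It splits, because the last term is free over $\Lambda_F$. Hence \eqref{eq:dual0} gives
\[ \varinjlim_j\Hom_{\Lambda_F}\bigl(\mathsf E^1(M(-3j)),L\bigr)\cong\Ext^1_{\Lambda\otimes A^\op}(M^\circ,L\otimes_FC),\]
naturally with respect to inclusions of graded bimodules in $Q$.

Now let $\xi$ be the class corresponding to $\phi$. By Lemma~\ref{lem:inner},
\[ \Ext^1_{\Lambda\otimes A^\op}(M^\circ,L\otimes_FD)=\Ext^1_{\Lambda\otimes D^\op}(D,L\otimes_FD)=0 .\]
So $\xi$ comes from a bimodule map $M^\circ\to L\otimes_F(D/C)$. Its target is $A$-torsion, so its kernel is $(M'')^\circ$ for a nonzero graded sub-bimodule $M''\subseteq M$. The class $\xi$ restricts to zero on this kernel. Take $M'=M''g^j$ with $j\gg0$.
\end{proof}

\begin{proposition}\label{prop:ineq}
Let $x,y\in\Lambda$ with $|x|=|y|=n\ge1$. Take curves $\sC_x$ of $x$ over $\kk(s)$ and $\sC_y$ of $y$ over $\kk(t)$, and extend scalars to $\kk(s,t)$. Then
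\[ d(x)d(y)-\sum_{i\in\mathbb Z}\dim\Hom_E\bigl(\sC_y|_E,\sC_x|_E(3i)\bigr)\le\delta n^2 .\]
\end{proposition}

\begin{proof}
We estimate, for $j\gg0$, the rank over $\kk(s,t)$ of the map
\[ \alpha:\Ext^1(\sC_y,\sC_x(-3j))\longrightarrow\varinjlim_i\Ext^1(\sC_y,\sC_x(3i)).\]
By Lemma~\ref{lem:bound}, the source has dimension at least $d(x)d(y)$. The kernel of the transition map from level $i-1$ to level $i$ is a quotient of $\Hom_E(\sC_y|_E,\sC_x|_E(3i))$. So the rank of $\alpha$ is at least the left side of the inequality.

For the upper bound, use the functor $\mathsf E^1$ with $\sC=\sC_y$ and $F=\kk(t)\cong\kk(y)$. Since $C_y\otimes_AD=D_F/(y-t)D_F$, we have
\[ \mathsf E^1(Q)=D_F/D_F(y-t)\cong D .\]
Here $D$ acts by left multiplication, and $t$ by right multiplication by $y$. The module $L=D/\Lambda\kk(y)$ is $\Lambda$-torsion, because $\Lambda$ is an order in $D$. Apply Proposition~\ref{prop:duality} to $\mathsf E^1(\Lambda S)\to\mathsf E^1(Q)\to L$. We obtain $M'\ne0$ such that $\mathsf E^1(M')$ maps into $\Lambda\kk(y)$. Localising, $\mathsf E^1(\kk(x)M')$ maps into $\kk(x)\Lambda\kk(y)$. Since $C_x\subseteq\kk(x)(M')^\circ$, we have $\sC_x(-3j)\subseteq\kk(x)M'$ for $j\gg0$. Hence the composite
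\[ \mathsf E^1(\sC_x(-3j))\to\Ext^1_{A_F}(C_y,C_x\otimes_\kk F)\to\mathsf E^1(Q)\]
has image in $\kk(x)\Lambda\kk(y)$. The second map is injective, since the simple $A$-torsionfree module $C_y$ has no nonzero map to the $A$-torsion module $(D/C_x)\otimes F$.

These are maps of modules over the domain $\kk(s)\otimes\kk(t)$, and the first becomes $\alpha$ over its fraction field. So the rank of $\alpha$ is at most the rank of $\Lambda$ over $\kk[x]\otimes\kk[y]$. If $\rho$ elements of $\Lambda_c$ are independent over this ring, then $\dim\Lambda_{c+an}\ge\rho a^2/2$ for all $a$. Thus $\rho\le\delta n^2$.
\end{proof}

\section{Discrete orders}\label{DISCRETE}

We can now carry out Noether's reduction.

\begin{theorem}\label{thm:discrete}
Let $\Lambda$ be a discrete order. After applying finitely many quadratic transformations to $\Lambda$, we have $\Lambda P=P$ for a nonzero finitely generated $\Gamma$-submodule $P\subset D$. Here either $\Gamma=A$, or $\Gamma$ is a quadric and $\deg\Lambda=8$.
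\end{theorem}

\begin{proof}
By Proposition~\ref{prop:full} we may assume that $\Lambda$ is full. Fix $\delta$ and $n$ as in Section~\ref{FIBRES}. There are infinitely many orbits on $E(\kk)$, so $\mc N_n$ has a section whose zeros avoid any given finite set of orbits. Choose $x_1,x_2,\ldots\in\Lambda$ with $|x_i|=n$, such that no orbit meets two of the divisors $Z(x_i)$.

If $0\ne u\in A$ and $\Lambda_nu\subseteq A$, then $C_{x_i}$ is a subquotient of $A_F/(x_iu-tu)A_F$. So the degrees $d(x_i)$ are bounded. Apply a product of quadratic transformations that makes $d=\liminf d(x_i)$ as small as possible.

Pass to a subsequence for which $d(x_i)=d$ and $Z(x_i)$ avoids $\Sigma=\Sigma(\Lambda,A)$. By Lemma~\ref{lem:mult}, a curve of $x_i$ meets $E$ only in the orbits of $\Sigma$ and of $Z(x_i)$, with total length $\delta n$ on the latter. Pick a point $p_o$ on each $o\in\Sigma$. Choose curves $\sC_i$ of $x_i$ that meet each orbit in at most one point, and meet $o\in\Sigma$ only in $p_o$. After passing to a further subsequence, the parts of the $\sC_i|_E$ on $\Sigma$ are all isomorphic to one sheaf $\mc T$.

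Let $m_1\ge m_2\ge\cdots$ list the lengths of the layers $\mathfrak m_{p_o}^l\mc T/\mathfrak m_{p_o}^{l+1}\mc T$, for $o\in\Sigma$ and $l\ge0$, padded with zeros. Then $\dim\End\mc T=\sum m_i^2$. For each $e$ there is a divisor $\dd$ of degree $e$ with $\len\sC_i|_\dd\ge m_1+\dots+m_e$ for all $i$. Counting lengths, and applying Proposition~\ref{prop:ineq} to $x_1$ and $x_2$, gives
\begin{equation}\label{eq:noether}
\kappa:=3d-\sum m_i=\delta n>0,\qquad d^2-\sum m_i^2\le n\kappa .
\end{equation}
Lemma~\ref{lem:nef} with $b=1$ gives
\begin{equation}\label{eq:lower}
d\ge3n,\qquad d-m_1\ge2n,\qquad\text{and so}\qquad 2d-m_1-m_2\ge4n .
\end{equation}

Take the divisor $\dd$ with $e=3$. We have $\sO_E(\sigma^{-j}\dd)\cong\mc L$ for at most one $j$. So after replacing $\sC_i$ by $\sC_i(-3l)$ and $\dd$ by $\tau^{-l}\dd$, with $l\gg0$, Proposition~\ref{prop:cremona} applies. By Lemma~\ref{lem:transform}, the resulting quadratic transformation $\theta$ satisfies $d(\theta x_i)\le2d-m_1-m_2-m_3$ for all $i$. The minimality of $d$ therefore gives
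\[ \alpha:=d-m_1-m_2-m_3\ge0 .\]

If $d=3n$, then Proposition~\ref{prop:stable} applies with $\Gamma=A$ and any nonzero $c\in C_{x_1}$, and we are done. So suppose that $d>3n$. Put $\beta=m_1-m_2$ and $\gamma=m_2-m_3$. We have
\[ d^2-\sum m_i^2-m_3\kappa=\alpha d+\beta(d-m_1)+\gamma(2d-m_1-m_2)+\sum_{i>3}m_i(m_3-m_i)\ge0,\]
so $m_3\le n$ by \eqref{eq:noether}. Similarly,
\begin{align*}
d^2-\sum m_i^2-n\kappa={}&\alpha(d-3n)+\beta(d-m_1-2n)+\gamma(2d-m_1-m_2-4n)\\
&+m_3(\alpha+2d-6n)+\sum_{i>3}m_i(n-m_i).
\end{align*}
By \eqref{eq:lower} every term on the right is nonnegative, so by \eqref{eq:noether} all of them vanish. Hence $\alpha=m_3=0$. Then $\gamma=m_2=d-m_1\ge2n$, and so $d=2d-m_1-m_2=4n$. It follows that $m_1=m_2=2n$ and $\delta=8$.

Thus $\mc T=\sO_\dd^{\oplus2n}$ with $\deg\dd=2$. If $\dd=2p$, replace $\sC_i$ by $\Theta_p\sC_i$ and $\dd$ by $p+\tau^{-1}p$; by \eqref{eq:theta} we still have $\len\sC_i|_\dd=4n$. So $\Gamma=A^\dd$ is a quadric. Lemma~\ref{lem:transform} gives, for each $i$, an element $c\ne0$ with $\dim_{\kk(x_i)}\kk(x_i)c\Gamma_j\le8nj+O(1)$. For $i\gg0$ the divisor $Z(x_i)$ avoids $\Sigma(\Lambda,\Gamma)$, and Proposition~\ref{prop:stable} completes the proof.
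\end{proof}

\begin{corollary}\label{cor:equiv}
Up to quadratic transformations and an inner automorphism, every discrete order $\Lambda$ is equivalent to a quadric or to some $T(\dd)^\circ$. In particular, $\deg\Lambda\le9$.
\end{corollary}

\begin{proof}
After conjugating, we may take $P\subseteq\Gamma$ in Theorem~\ref{thm:discrete}. Then $\Lambda\cap\Gamma$ contains the nonzero left ideal $\Lambda\cap P$ of $\Lambda$, so it is an order equivalent to $\Lambda$. Apply Theorem~\ref{thm:quoted}(3). In the quadric case the divisor is zero, since $\deg\Lambda=\deg\Gamma$.
\end{proof}

For elliptic orders, a second use of Proposition~\ref{prop:duality} turns equivalence into equality.

\begin{theorem}\label{thm:ell}
Let $\Lambda$ be an elliptic order of degree $\delta\ne8$. After quadratic transformations and conjugation by a homogeneous element of $Q$, we have $\Lambda=T(\dd)^\circ$ with $\deg\dd=9-\delta$.
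\end{theorem}

\begin{proof}
As above, we may assume that $\Lambda P=P$ with $P\subseteq A$, and that $\Lambda\cap A$ is an order. By Theorem~\ref{thm:quoted}(4), some $r\ne0$ lies in every nonzero ideal of $\Lambda\cap A$, and hence in every nonzero ideal of $\Lambda$. If $P'\subseteq P$ is a nonzero sub-bimodule, then $P/P'$ is $\Lambda$-torsion and finitely generated over $A$. Its left annihilator is therefore nonzero, so $rP\subseteq P'$. Replacing $P$ by $\Lambda rP$, we may assume that $P$ is a simple bimodule.

The homogeneous elements of $PS[g^{-1}]$ with $\nu\ge0$ span a finitely generated $S$-module $N$. Its sheaf $\sP$ has $\sP|_E$ invertible. The sheaf $\Lambda_1\sP\subseteq\sP(3)$ contains $\sP$. The quotient is generated by $\gr_1\Lambda$ and $\sP|_E$, so it has colength $9-\delta$ in $\sP(3)|_E$. Hence $\Lambda_1\sP=\sP^{(1)}$, for $b=3$ and some divisor of degree $9-\delta$. For $b=3$ all the $\Phi_j$ are equal, and they preserve surjections. As $\Lambda_a=\Lambda_1^a$, it follows that $\Lambda_a\sP=\sP^{(a)}$ for all $a$.

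By Lemma~\ref{lem:iterate}(2), $\Hom(\sP,\sP^{(a)}/\sP^{(a-1)})$ has dimension $\delta a$. So it is the image of $\Lambda_a\subseteq\Hom(\sP,\sP^{(a)})$, and $\Ext^1(\sP,\sP^{(a-1)})\to\Ext^1(\sP,\sP^{(a)})$ is injective. Take $\sC=\sP$ and $F=\kk$ in Section~\ref{INEQUALITY}, and put $M=\Lambda N$. We have shown that $\Ext^1(\sP,\sP)$ embeds in $\mathsf E^1(M)$.

The module $\mathsf E^1(M)$ is $\Lambda$-torsion, since $D\otimes_\Lambda\mathsf E^1(M)=\Ext^1_A(P,D)=0$. Apply Proposition~\ref{prop:duality} to its identity map. As $P$ is simple, the resulting $M'$ contains some $Mg^j$, so $\mathsf E^1(Mg^j)\to\mathsf E^1(M)$ is zero. This map is also surjective. Indeed, by Lemma~\ref{lem:iterate}(2), $M/Mg^j$ is a union of sheaves of finite length, and $\Ext^1(\sP,\sO_p)=0$ for all $p$. Thus $\mathsf E^1(M)=0$, and so $\Ext^1(\sP,\sP)=0$.

A torsionfree sheaf of rank one has $\chi(\sP,\sP)=1-2c$, where $c\ge0$, with $c=0$ only for twists of $\sO$ \cite[Theorem~3.5, Corollary~3.6]{DV}. So $\sP$ is such a twist, and $\Lambda\subseteq qAq^{-1}$ for a homogeneous $q\in Q$. After conjugating, $\Lambda\subseteq A$. Then $\Lambda_1g$ is the space of elements of $T_1$ that vanish on a divisor $\dd$ of degree $9-\delta$, and this space generates $T(\dd)$.
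\end{proof}

\section{Arbitrary noetherian algebras}\label{ARBITRARY}

It remains to show that noetherian algebras give discrete orders, and to deduce the results of the introduction. The next lemma is in the spirit of Artin's study of the valuations of $D$ \cite{Ar}.

Let $R$ be a $\mathbb Z$-graded noetherian algebra with graded quotient ring $D[z^{\pm1}]$. Suppose that $\pi\in\{z,z^{-1}\}$ lies in $R$ and is not a unit. Let $\rho$ be reduced rank over $R/\pi R$. Call a left $R$-module \emph{negligible} if each finitely generated submodule $Y$ has $\rho(Y/\pi Y)=0$. By the Artin--Rees lemma, it suffices to test $Y$ itself when the module is finitely generated, and negligible modules form a Serre subcategory. The module $R/\pi R$ is not negligible.

\begin{lemma}\label{lem:valuation}
Let $\Gamma$ be a finitely generated subalgebra of $D_0$. Then $\pi^{-j}R/(\pi^{-j}R\cap R\Gamma)$ is not negligible for some $j\ge0$.
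\end{lemma}

\begin{proof}
Put $N_b=RA_b$. Right multiplication embeds $N_b$ in $R$, with cokernel $X$, say. The kernel of $\pi$ on $X$ has reduced rank at most $\rho(X/\pi X)$, as one sees from the $\pi$-power torsion of $X$. So $\rho(N_b/\pi N_b)\le\rho(R/\pi R)$. Thus $Y=\bigoplus_bN_b/\pi N_b$ is a noetherian $(R/\pi R)\otimes T^\op$-module, graded by $b$, with $\rho(Y_b)$ bounded.

We claim that every such module $Y$ satisfies $\rho(Y_{b+m}/Y_ba)=0$ for $b\gg0$, whenever $a\in T_m\smallsetminus gT$ and $m\ge1$. The claim passes to extensions, so it suffices to treat three cases.

If the homogeneous elements of $T\smallsetminus gT$ act injectively, the claim follows from the boundedness of $\rho(Y_b)$. Suppose next that $Y$ is torsion for these elements and $Yg=0$. Then $Y$ is a quotient of a finite sum of shifts of modules $R\otimes T/(cT+gT)$, with $c\notin gT$. On these, $a$ is surjective in large degree, since $\tau$ has no finite orbit. Suppose finally that $Y$ is $T$-torsion and $g$-torsionfree. Then the $Y_b$ form an increasing chain in $Y^\circ$, and $Y^\circ/Y_{b_0}$ is negligible for some $b_0$. Some nonzero $c\in A$ kills the finitely generated $R$-module $Y_{b_0}$, so $Y^\circ c$ is negligible. As $AcA=A$, the module $Y^\circ$ is negligible. This proves the claim.

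Hence $N_{b+m}/N_ba$ is negligible for $b\gg0$, whenever $a\in A$ and $|a|=m\ge1$. Any $u\in D_0$ has the form $a'a^{-1}$, with $a$ as above and $a'\in A_m$. So $(N_b+N_bu)/N_b$ is negligible for $b\gg0$. Choose one $b$ that works for a finite generating set of $\Gamma$. Induction on word length shows that $N_b\Gamma/N_b$ is negligible.

If the lemma fails, then $\pi^{-j}R/(\pi^{-j}R\cap N_b)$ is negligible for all $j$. But the chain $\pi^{-j}R\cap N_b$ stabilises, so for large $j$ this module maps onto $R/\pi R$. This is a contradiction.
\end{proof}

We also need \cite[Lemma~3.9]{RSS4}, which says the following. Let $U\subset T_{(g)}^{(l)}$ be cg and noetherian, with $g^l\in U$ and $U\not\subseteq\kk+gT_{(g)}$. Then $\widehat U=\{u\in T_{(g)}:ug^j\in U\text{ for some }j\ge0\}$ is cg and noetherian, and is a finite $U$-module on both sides.

\begin{proof}[Proof of Theorem~\ref{ithm:main}]
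(1) Suppose that $\Lambda\subseteq D_0$. The noetherian ring $R'=R[z]$ satisfies $R'\Lambda\supseteq z^{-j}R'_{\ge j}$ for all $j$. Finite dimensional graded $R'$-modules are negligible, because $R'/zR'$ is infinite dimensional. This contradicts Lemma~\ref{lem:valuation} with $\pi=z$.

So the maximum $\lambda$ of $|v|/m$, over homogeneous generators $vz^m$ of $R$ of positive degree, is positive. Fix a generator $vz^m$ attaining it. Clearly $R[z]\subseteq\sR(\Lambda,\lambda)$. The noetherian ring $R''=R[z^{-1}]$ satisfies $R''\kk[v^{-1}]\supseteq z^jR''$ for all $j$, and $v^{-1}\in D_0$. By Lemma~\ref{lem:valuation}, $z^{-1}$ must be a unit of $R''$. Thus $z$ is integral over $R$, and $R[z]$ is a finite $R$-module.

Put $l=|v|$. The map $uz^{mj}\mapsto ug^{lj}$ identifies $R[z]^{(m)}$ with an algebra $U$ as above, and $\widehat U=\bigoplus_{j\in\mathbb Z}\Lambda_jg^j$. So $\Lambda$ is discrete, and $\sR(\Lambda,\lambda)^{(m)}$ is finite over $R[z]^{(m)}$. Multiplication by powers of $z$ embeds the other residue classes of $\sR(\Lambda,\lambda)$ in this Veronese ring. Part~(1) follows.

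(2) This is now Corollary~\ref{cor:equiv}.

(3) By (1), $R=\sR(\Lambda,\lambda)$. If $\Lambda'\supseteq\Lambda$ is equivalent to $\Lambda$, then $\sR(\Lambda',\lambda)$ is equivalent to $R$. So $\Lambda$ is a maximal order. Choose nonzero elements with $a\Lambda b\subseteq\Gamma$ and $b'\Gamma a'\subseteq\Lambda$, where $b\in\Lambda$ and $b'\in\Gamma$. The bimodule $N=\Lambda bb'\Gamma$ is finitely generated on both sides. Hence $\End_\Gamma(N^{**})$ contains $\Lambda$ and is equivalent to it, so the two are equal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{icor:min}]
Take $z=g$. Each algebra in question lies in $\sR(\Lambda,1)$ for a discrete $\Lambda$. So minimal models correspond to the discrete orders that are maximal under inclusion.

By Proposition~\ref{prop:full} and Corollary~\ref{cor:equiv}, a discrete order has a full discrete overring $\Lambda'$ of largest possible degree. Say $\gr\Lambda'$ equals $B(E,\mc N,\tau)$ in large degree. If $\Lambda''\supseteq\Lambda'$ is discrete, then $\gr\Lambda''$ equals $\gr\Lambda'$ in large degree, by Theorem~\ref{thm:quoted}(2), and so lies in $B(E,\mc N,\tau)$. Thus $\dim\Lambda''/\Lambda'$ is bounded, and a maximal $\Lambda''$ exists.

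By Theorem~\ref{thm:discrete}, we may assume that a maximal discrete order lies in $\End_\Gamma(P^{**})$. The associated graded ring of the latter lies in $\End_{\gr\Gamma}(\gr P^{**})$, and so in a twisted homogeneous coordinate ring. By Theorem~\ref{thm:quoted}(1), $\End_\Gamma(P^{**})$ is discrete, so the two orders coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:ell}]
Identify $Q_{gr}(T')$ with $D[z^{\pm1}]$, where $z$ is the central element of $T'$. By \cite[Theorem~6.7]{Rg}, $T'$ is a maximal order, so $T'=\sR(\Lambda,\lambda)$. Since $T'/zT'$ is a domain, $a\mapsto\lceil|a|/\lambda\rceil$ is additive on products of nonzero elements of $\Lambda$. Taking powers shows that it equals $|a|/\lambda$. Its values generate $\mathbb Z$, as do those of $|a|$, so $\lambda=1$.

Thus $\Lambda$ is an elliptic order, and Theorem~\ref{thm:ell} applies when $\delta\ne8$. When $\delta=8$, a one-point blowup of $T'$ is elliptic of degree $7$ with the same quotient ring \cite[Theorem~1.1]{Rg}.
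\end{proof}

\begin{proof}[Proof of Corollary~\ref{icor:aut}]
Extend $\phi\in\operatorname{Aut}_\kk D$ to $D[g^{\pm1}]$ by fixing $g$. The last proof, applied to $\phi(T)$, shows that $\phi$ preserves $\nu$ and that $\phi(A)$ is elliptic of degree $9$. By Theorem~\ref{thm:ell}, after composing with quadratic transformations and a conjugation, we have $\phi(A)=A$. A filtered automorphism of $A$ comes from a graded automorphism of its Rees ring $T$.
\end{proof}

\end{document}
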